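# p-adic Calabi quasimorphisms and the Hofer diameter of monotone toric manifolds and del Pezzo surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Hofer diameter conjecture for all monotone toric manifolds and all monotone del Pezzo surfaces. This includes the monotone one-point blow-up of CP², a case raised by McDuff. In dimension at least four we construct, for each of these manifolds, an isometric infinite-dimensional flat in the Hamiltonian group and a continuum of independent Hofer-Lipschitz quasimorphisms on it. We also prove the conjecture of Tonkonog and Vianna on non-displaceable tori in CP². The method is to run Ostrover's construction of Calabi quasimorphisms with a p-adic valuation built into the action filtration.

## 1. Introduction

For a closed symplectic manifold M, the Hofer norm of φ ∈ Ham(M) is

$$\|\varphi\|=\inf\int_0^1(\max H_t-\min H_t)\,dt,$$

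where H ranges over the Hamiltonians generating φ. The Hofer diameter conjecture [MS, Problem 20] says that this norm is always unbounded.

### Previous results

The conjecture is known for surfaces, for symplectically aspherical manifolds, for CPⁿ [EP], and under various conditions on quantum cohomology [McD] or dynamics [U]. The main difficulty is that spectral invariants live on the universal cover of Ham(M) and need not descend [Os, McD]. McDuff [McD, §1] singles out the monotone one-point blow-up of CP² as an open case.

The strongest related results that I know are the following.

- Ham(S²) contains quasi-flats of every dimension [CGHS] and infinite-dimensional flats [PS].
- Bulk deformations give a continuum of Calabi quasimorphisms for the monotone S²×S², the cubic surface and some non-monotone toric manifolds [FOOO].
- There are non-trivial Hofer-Lipschitz quasimorphisms for quadrics and for the monotone blow-ups of CP² at two, three and four points [Kaw].
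- For n ≥ 2, the coefficient fields ℂ and 𝔽₂ give two independent Calabi quasimorphisms on Ham(CPⁿ) [KS].
- Jo and Kang [JK] use integer coefficients to construct infinite-dimensional quasi-flats for CPⁿ, quadrics, Grassmannians and low-degree complete intersections. They need a hyperplane section of degree smaller than the Fano index. This excludes index one, and hence every blow-up of CP².

### New results

In Theorems A–C, **M is a closed monotone toric manifold of dimension at least four, or a monotone del Pezzo surface.**

**Theorem A.** *There is a homomorphism Φ: C_c^∞(0,1) → Ham(M) with ‖Φ(h)‖ = max h − min h. In particular, Ham(M) has infinite Hofer diameter. The same holds for every closed, simply connected, monotone product M×N.*

**Theorem B.** *Ham(M) carries a continuum of linearly independent homogeneous quasimorphisms that are Lipschitz for the Hofer norm. For M = CPⁿ, n ≥ 2, they can be taken to be Calabi quasimorphisms.*

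**Theorem C.** *M contains a continuum of pairwise disjoint non-displaceable Lagrangian tori. In CPⁿ, with lines of area n+1, the Chekanov-type tori L_A of §5 with 1 < A < 1+1/n cannot be Hamiltonianly displaced from themselves or from the Clifford torus.*

For n = 2, the L_A are the tori T_a of Tonkonog and Vianna [TV], with a = 1−2A/3 ∈ (0,1/3). They conjectured that these tori are non-displaceable, and proved non-displaceability from the Clifford torus for a ≤ 1/9.

Theorem A overlaps the work cited above in examples such as CPⁿ and S²×S². To my knowledge, Theorems B and C are new already for CP². We make no claim about non-monotone symplectic forms.

### The idea

Extending Entov and Polterovich [EP], Ostrover [Os] obtains a quasimorphism from three ingredients: a field summand in the degree component of the unit in quantum homology, a non-Archimedean norm, and Poincaré duality. His norm is trivial on ℚ.

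Floer-theoretic counts are integers, so the action estimates survive if we also let a prime p lower the action by an arbitrary amount τ > 0. This gives a quasimorphism for each τ. Now suppose that the disc potential of a monotone torus has a critical point whose coordinates are not all p-adic units. As τ varies, this critical point is carried by a moving family of non-monotone tori. On Hamiltonian loops, however, all the quasimorphisms agree.

The results of [KS], [JK] and [TV] on integer and torsion coefficients suggested this construction. Continuous families of tori detected by quasimorphisms appear in [FOOO]. The normed viewpoint on Floer complexes is developed in [UZ], and Kartal [Kar] used p-adic Floer coefficients for a different purpose.

We use standard monotone Floer theory: continuation maps, products, PSS maps, pearl complexes and their orientations. See [EP, Al, BC1, BC2, Z].

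## 2. Spectral invariants with a p-adic filtration

In §§2–4, M is any closed simply connected symplectic manifold of dimension 2n with [ω] = c₁.

Let K = ℂ_p. This field is complete, algebraically closed, and abstractly isomorphic to ℂ. Let O be its valuation ring. A *coefficient system* consists of

- a valuation v = τv_p, where τ > 0;
- a homomorphism b: H₂(M;ℤ) → O^×.

Let QH* = H*(M;K)[q,q⁻¹], with deg q = 2. In the quantum product, spheres of class B have weight b(B)q^{c₁(B)}. The degree zero part QH⁰ is a finite-dimensional commutative K-algebra that does not depend on τ. It plays the role of Ostrover's QH_{2n}.

### 2.1. Definition and basic properties

Let H be nondegenerate. Choose a capping disc for each one-periodic orbit x, and put

$$\mathcal A(x)=\int_0^1H_t(x(t))\,dt-\int_{\rm cap}\omega .$$

The Floer complex CF*(H) is the free K[q,q⁻¹]-module on the orbits. A cylinder that closes up with the cappings to a class B has weight ±b(B)q^{c₁(B)}. We grade so that the differential has degree one and the maximum of a small Morse function has degree zero. The differential lowers action, and each CF^k(H) is finite-dimensional over K.

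Define the *level* of a chain by

$$\ell\Big(\sum\kappa_{x,m}\,q^m x\Big)=\max_{x,m}\big(\mathcal A(x)-m-v(\kappa_{x,m})\big).$$

For a nonzero homogeneous class a ∈ QH*, set

$$c(a,H)=\inf\{\ell(z): z\in CF^{\deg a}(H)\text{ represents }\mathrm{PSS}(a)\}.$$

The following lemma shows that this infimum is finite and attained.

**Lemma 2.1.** *Fix real numbers α_i. Give K^d and its dual the levels ℓ(z) = max(α_i − v(z_i)) and ℓ^∨(ξ) = max(−α_i − v(ξ_i)). If U is a subspace and z ∉ U, then*

$$\min_{z'\in z+U}\ell(z')=\max_{0\ne\xi\in U^\perp}\big(-v(\xi(z))-\ell^\vee(\xi)\big),$$

*and both extrema are attained.*

*Proof.* The ultrametric inequality gives "≥". If U = 0, a coordinate functional gives equality.

Otherwise choose 0 ≠ y ∈ U and an index i at which ℓ(y) is attained. The projection π(z) = z − (z_i/y_i)y onto the i-th coordinate hyperplane preserves cosets of U and does not increase ℓ. Hence ℓ^∨(ξ∘π) ≤ ℓ^∨(ξ). Now apply induction to πU and πz in that hyperplane. ∎

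The differential, continuation maps, pair-of-pants products and PSS maps all have matrix entries in O. By the ultrametric inequality, their usual action estimates therefore hold for ℓ. This gives the following properties.

1. c(κq^m a,H) = c(a,H) − m − v(κ) for κ ∈ K^×.
2. ∫min(H_t−G_t)dt ≤ c(a,H) − c(a,G) ≤ ∫max(H_t−G_t)dt. Thus c extends to all Hamiltonians. Also c(1,0) ≤ 0.
3. For mean-zero H, the number c(a,H) depends only on the element φ of the universal cover $\widetilde{\rm Ham}(M)$ generated by H.
4. c(a∗a′,φψ) ≤ c(a,φ) + c(a′,ψ).
5. For 0 ≠ a ∈ QH⁰ and the Poincaré pairing ⟨ , ⟩: QH⁰ × QH^{2n} → K,

$$c(a,\varphi)=\sup_{0\ne a'\in QH^{2n}}\big(-v\langle a,a'\rangle-c(a',\varphi^{-1})\big).$$

For (3), recall that homotopic paths differ by a contractible Hamiltonian loop. This loop identifies their capped orbits, actions and Floer trajectories, compatibly with PSS (see [U, §5]). Changing a capping changes the corresponding generator by a power of q and a unit of O, so the identification preserves ℓ.

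For (5), time reversal identifies CF^{2n}(φ⁻¹) with the dual of CF⁰(φ). Dual basis elements have opposite actions, and the induced pairing on homology is the Poincaré pairing, as in [Os, §8]. Apply Lemma 2.1 with U the space of boundaries. Then U^⊥ is the space of cycles of the dual complex. The degenerate case follows from (2).

### 2.2. Loops

Let γ be a Hamiltonian loop, generated by a mean-zero Hamiltonian. For a capped orbit x, let m(x) be the Maslov index of the linearized loop. We normalize it so that attaching a sphere B to the capping adds c₁(B). Then

$$I(\gamma)=\mathcal A(x)+m(x)$$

does not depend on x or on the capping. It is Polterovich's mixed action–Maslov homomorphism I: π₁Ham(M) → ℝ; see [P, EP]. It does not involve the coefficient system.

**Lemma 2.2.** *For 0 ≠ a ∈ QH⁰ there is a constant C(a), with C(1) = 0, such that c(a,γ) ≤ I(γ) + n + C(a) for every loop γ.*

*Proof.* Perturb γ by the flow of a small Morse function. The orbits now correspond to its critical points. A generator q^k x has degree 2k + 2m(x) + j, where 0 ≤ j ≤ 2n is the Morse coindex. In degree zero, its action is therefore arbitrarily close to I(γ) + j/2 ≤ I(γ) + n.

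Choose κ ∈ K^× such that κa is defined over O, taking κ = 1 if a = 1. Then PSS(κa) has a representative with coefficients in O. So we may take C(a) = v(κ). ∎

### 2.3. Quasimorphisms

Call an idempotent 0 ≠ e ∈ QH⁰ a *field idempotent* if e∗QH⁰ = Ke.

**Proposition 2.3.** *Let e be a field idempotent. Then*

$$r_e(\varphi)=\lim_{k\to\infty}c(e,\varphi^k)/k$$

*is a homogeneous quasimorphism on $\widetilde{\rm Ham}(M)$ with the following properties.*

- *(i) ∫min H_t dt ≤ r_e(φ_H) ≤ ∫max H_t dt for mean-zero H.*
- *(ii) r_e = I on π₁Ham(M).*
- *(iii) −vol(M)·r_e is a Calabi quasimorphism. That is, it equals ∫∫H_t ωⁿ dt whenever H is supported in a displaceable open set.*

*Proof.* We follow Ostrover's argument. Let a′ ∈ QH^{2n} satisfy ⟨e,a′⟩ ≠ 0, and write e∗a′ = κqⁿe. By the Frobenius property, ⟨e,a′⟩ = κθ, where θ = ⟨1,qⁿe⟩. So κ and θ are nonzero. Properties (1) and (4) give

$$c(e,\varphi^{-1})-n-v(\kappa)\le c(a',\varphi^{-1})+c(e,\mathrm{id}).$$

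Substituting in (5), we obtain

$$c(e,\varphi)+c(e,\varphi^{-1})\le D:=n-v(\theta)+c(e,\mathrm{id}).$$

Together with (4), this gives

$$c(e,\varphi)+c(e,\psi)-D\le c(e,\varphi\psi)\le c(e,\varphi)+c(e,\psi).$$

So r_e is a homogeneous quasimorphism. Statement (i) follows from (2). Lemma 2.2 gives r_e ≤ I on loops, and applying this to inverse loops proves (ii).

For (iii), choose a nondegenerate ψ that displaces the open set. For s ∈ ℝ, the maps ψφ_{sH} have the same nondegenerate fixed points. If we do not normalize sH, the actions of these fixed points are independent of s. This is Ostrover's displacement argument, as used in [EP].

By Lemma 2.1, the spectral invariant lies in the sum of this fixed action spectrum and v(K^×), which is a countable set. It is continuous in s, hence constant. Apply this to the iterates of φ_H, normalize, and homogenize to obtain (iii). ∎

For autonomous H, put ζ_e(H) = lim c(e,kH)/k. This equals r_e(φ_H) plus the mean of H. In particular, ζ_e is odd and invariant under Ham(M).

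## 3. Lagrangian control

Write μ for the Maslov class. Call an ω-Lagrangian torus L *tamely monotone* if there is a symplectic form η such that

- η|_L = 0 and [η] = μ/2 in H²(M,L;ℝ);
- some almost complex structure J is tamed by both ω and η.

Such J form an open set. Every nonconstant J-disc on L has Maslov index at least two. Give L the spin structure of its translation-invariant framing. For μ(β) = 2, let n_β be the signed number of discs of class β through a generic point of L. These are the usual invariants of the monotone torus L ⊂ (M,η).

A character χ: H₂(M,L;ℤ) → K^× is *critical* if

$$\sum_{\mu(\beta)=2}n_\beta\,\chi(\beta)\,\partial\beta=0\quad\text{in }H_1(L;K). \tag{3.1}$$

Choose a perfect Morse function on L and a generic J as above. Form the pearl complex H*(L;K)[q,q⁻¹], giving a configuration of class β the weight χ(β)q^{μ(β)/2}. We use two standard facts about monotone tori. They involve only finite sums, so they hold over K ≅ ℂ.

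- If χ is critical, the pearl differential vanishes [BC2, Proposition 3.3.1].
- If b is the restriction of χ to H₂(M), the quantum module action on the unit defines a linear map CO_χ from QH* to pearl cohomology, with CO_χ(1) = 1 [BC1, BC2].

Define a level on the pearl complex by the formula of §2.1, giving every Morse critical point action zero.

**Proposition 3.1.** *Let L be tamely monotone, and let χ be a critical character with*

$$v(\chi(\beta))=\omega(\beta)-\mu(\beta)/2\quad\text{for all }\beta. \tag{3.2}$$

*Use the coefficient system given by v and b = χ|H₂(M). Then, for autonomous H and a ∈ QH⁰ with CO_χ(a) ≠ 0,*

$$c(a,H)\ge\min_LH+\ell(\mathrm{CO}_\chi(a)).$$

*In particular, c(1,H) ≥ min_L H. If e is a field idempotent with CO_χ(e) ≠ 0, then*

$$\min_LH\le\zeta_e(H)\le\max_LH. \tag{3.3}$$

*Proof.* The right side of (3.2) vanishes on H₂(M), so b takes values in O^×. Condition (3.2) says that **the weight χ(β)q^{μ(β)/2} has level exactly −ω(β).**

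Perturb H slightly so that it is nondegenerate and has no orbit contained in L. We use the comparison map Ψ from CF*(H) to the pearl complex [Al, BC1]. Since L need not be ω-monotone, we check that Ψ is defined.

A configuration from an orbit x to a Morse critical point y consists of two pieces:

- a Floer half-cylinder u: (−∞,0]×S¹ → M, asymptotic to x, with boundary on L;
- a pearly trajectory from u(0,0) to y.

On the half-cylinder we use generic domain-dependent ω-tame almost complex structures, equal to J on the boundary. Together with the capping of x, a configuration has a class β ∈ H₂(M,L). Rigid configurations contribute ±χ(β)q^{μ(β)/2}y to Ψ(x). The total energy of a configuration is

$$0\le E=\mathcal A(x)+\omega(\beta)-\int_0^1H_t(u(0,t))\,dt. \tag{3.4}$$

So Gromov compactness applies whenever ω(β) is bounded above. Every nonconstant sphere has c₁ ≥ 1, and every nonconstant disc has μ ≥ 2. The index arguments of the monotone case therefore apply unchanged: deleting a side bubble, or reducing a non-simple pearly configuration, lowers the index by at least two.

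Consequently there are finitely many rigid configurations below each area bound. In each class β, the ends of the one-dimensional moduli spaces are the usual ones. They are Floer breaking, Morse breaking, and the cancelling pairs in which a disc splits off or a gradient segment shrinks to a point.

For fixed x and y, the index fixes μ(β). By (3.2), v(χ(β)) → ∞ as ω(β) → ∞. Hence the series defining Ψ converge in K. The chain map identity holds class by class, so it holds for the sums. The same reasoning applies to the usual gluing homotopy from Ψ∘PSS to CO_χ.

By (3.4),

$$\ell(\Psi z)\le\ell(z)-\int_0^1\min_LH_t\,dt.$$

If z represents PSS(a), then Ψz = CO_χ(a) as a chain, because the pearl differential vanishes. Letting the perturbation of H tend to zero proves the first inequality.

For a = e, homogenization gives ζ_e(H) ≥ min_L H. Since ζ_e is odd, (3.3) follows. ∎

## 4. An arithmetic criterion for flats

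**Theorem 4.1.** *Let L ⊂ M be a monotone Lagrangian torus. Suppose that χ: H₂(M,L;ℤ) → ℂ_p^× is critical, and that v_p∘χ vanishes on H₂(M) but is not identically zero.*

*(a) The conclusions of Theorem A hold for M.*

*(b) Suppose also that CO_χ(e) ≠ 0 for some field idempotent e. Then Ham(M) carries a continuum of independent Hofer-Lipschitz homogeneous quasimorphisms, and M contains a continuum of disjoint non-displaceable tori.*

*Proof.* Write v_p(χ(β)) = w(∂β), where 0 ≠ w ∈ H¹(L;ℝ). Represent w by a constant one-form. In a Weinstein neighborhood of L, let L_τ be the graph of τw, for 0 ≤ τ ≤ τ₀. These tori are pairwise disjoint.

For small τ₀, there are diffeomorphisms ψ_τ of M that are C¹-close to the identity and take L to L_τ. We use them to identify relative homology groups. The form η = (ψ_τ)_*ω shows that L_τ is tamely monotone, with the same numbers n_β and the same map CO_χ as L. Relative to L_τ,

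$$\omega(\beta)=\mu(\beta)/2+\tau\,w(\partial\beta).$$

So (3.2) holds for L_τ with v = τv_p. Denote the corresponding invariants by c_τ, r_τ and ζ_τ.

Choose a smooth function F on M that equals τ/τ₀ on each L_τ. For h ∈ C_c^∞(0,1), extended by zero, let Φ(h) be the time-one map of H = h∘F. These Hamiltonians Poisson commute, so Φ is a homomorphism. Clearly ‖Φ(h)‖ ≤ max h − min h.

(a) Choose τ,σ ∈ (0,τ₀) such that h attains its maximum at τ/τ₀ and its minimum at σ/τ₀. For each integer k ≥ 1, Proposition 3.1 gives

$$c_\tau(1,kH)+c_\sigma(1,-kH)\ge k(\max h-\min h).$$

The left side does not change if we normalize H to have mean zero.

Let G be any mean-zero Hamiltonian generating Φ(h)^k. In the universal cover, φ_{kH} = γφ_G for some loop γ. By (2), (4) and Lemma 2.2,

$$c_\tau(1,\varphi_{kH})\le I(\gamma)+n+\int_0^1\max G_t\,dt,$$

$$c_\sigma(1,\varphi_{kH}^{-1})\le -I(\gamma)+n-\int_0^1\min G_t\,dt.$$

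Add these inequalities and take the infimum over G:

$$k(\max h-\min h)\le\|\Phi(h)^k\|+2n\le k\|\Phi(h)\|+2n.$$

Letting k → ∞ proves ‖Φ(h)‖ = max h − min h.

For M×N, pull back b and H. Add a small Morse function on N with a unique maximum. The Floer complex is then the tensor product of CF*(H) with the Morse complex of N. Taking the coefficient of the maximum is a chain map to CF*(H). It preserves the unit class and increases levels by an arbitrarily small amount at most. So the same lower bounds on c_τ and c_σ hold on M×N, and the rest of the proof is unchanged.

(b) Fix σ ∈ (0,τ₀). By Proposition 2.3(ii), the homogeneous quasimorphism r_τ − r_σ vanishes on the central subgroup π₁Ham(M). It therefore descends to Ham(M). By Proposition 2.3(i), its absolute value is at most the Hofer norm. Property (2), applied to iterates, gives the corresponding Lipschitz estimate for pairs of elements. By (3.3),

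$$(r_\tau-r_\sigma)(\Phi(h))=h(\tau/\tau_0)-h(\sigma/\tau_0).$$

So these quasimorphisms, for τ ≠ σ, are linearly independent.

Finally, (3.3) holds for every Hamiltonian image φ(L_τ), since ζ_τ is invariant. If φ(L_τ) were disjoint from L_τ, a function equal to 0 on one torus and 1 on the other would contradict (3.3). ∎

If QH⁰ is semisimple, the extra hypothesis in (b) is automatic, because 1 is then a sum of field idempotents.

## 5. Toric manifolds

Let M be monotone and toric, with n ≥ 2 and its standard Kähler structure. Its moment polytope is

$$\Delta=\{\xi:\langle\nu_i,\xi\rangle\ge-1,\ 1\le i\le N\}.$$

Let D_i be the toric divisors. Intersection with the D_i identifies H₂(M;ℤ) with

$$V=\Big\{x\in\mathbb Z^N:\sum x_i\nu_i=0\Big\}.$$

Each coordinate x_i is a primitive linear function on V. Indeed, the divisors that miss a given vertex form a basis of H²(M;ℤ), and every divisor misses some vertex.

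Given a vertex, number the facets through it by 1,…,n, and put s(x) = x₁+⋯+x_n.

### 5.1. Choosing the vertex and the prime

**Lemma 5.1.** *There are a vertex, a prime p and a point x ∈ V⊗ℂ_p such that:*

- *all x_i are p-adic units;*
- *0 < v_p(s(x)) < ∞;*
- *QH⁰ is semisimple for the twist b_x(B) = ∏ x_i^{B·D_i}.*

*Proof.* Since Δ is bounded, there is x° ∈ V⊗ℝ with all coordinates positive. Choose a vertex on a facet whose coordinate x°_i is largest. Since n ≥ 2, we have s(x°) > x°_j for every j.

Suppose first that s is proportional to none of the coordinate functions. This remains true modulo any large prime p. Suppose instead that s = κx_j. Then κ is an integer by primitivity, and κ ≥ 2. In this case choose p dividing κ.

In both cases, no coordinate vanishes identically on the kernel of s in $V\otimes\overline{\mathbb F}_p$. Choose a point of this kernel with all coordinates nonzero. Its lifts to V⊗O form a nonempty p-adically open set, which is Zariski dense. Every lift has unit coordinates and satisfies v_p(s(x)) > 0.

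The quantum cohomology of a toric Fano manifold is semisimple for a nonempty Zariski open set of twists [OT]. The map x ↦ b_x is dominant, because its logarithmic differential at x° is the positive definite form Σ ξ_i²/x°_i on V⊗ℝ. So some lift has s(x) ≠ 0 and gives a semisimple algebra. ∎

### 5.2. The tori

The construction and disc count below follow the method of Auroux [Au]. The untwisted wall-crossing formula for monotone toric mutations is in [PT]. We need the relative classes of the discs, so we give a direct proof. It works for any vertex.

Take ν₁,…,ν_n as the standard basis. For j > n, put k_j = −Σ_i ν_{j,i}. The vertex (−1,…,−1) does not lie on the j-th facet, so k_j ≥ 0. Put k = max k_j, which is at least 1 because Δ is bounded.

Let z₁,…,z_n be the coordinates of the affine chart at the vertex, and put f = z₁⋯z_n. For f₀ ∈ ℂ^×, let D₀ be the closure of {f = f₀} ⊂ (ℂ^×)ⁿ. Then

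$$\operatorname{div}z_i=D_i+\sum_{j>n}\nu_{j,i}D_j,\qquad \operatorname{div}(f-f_0)=D_0-\sum_{j>n}k_jD_j .$$

Let S be the (n−1)-dimensional subtorus preserving f. Let Z be the moment map preimage of the segment λ(1,…,1), −1 < λ < 1/k. On Z, the standard toric coordinates satisfy

$$|f|^2=\mathrm{const}\cdot(1+\lambda)^n\prod_{j>n}(1-k_j\lambda)^{-k_j}.$$

This increases from 0 to ∞. Thus f: Z → ℂ^× is a principal S-bundle, and on Z each |z_i| is a function of |f|. The reduced form is dλ∧d(arg f)/2π, with total area 1+1/k.

For 1 ≤ A < 1+1/k, choose a smooth closed disc Ω ⊂ ℂ^× of area A, and a point f₀ in its interior. Define the Lagrangian torus

$$L_A=Z\cap f^{-1}(\partial\Omega).$$

Let w(β) be the winding number of f−f₀ along ∂β. The function f itself has winding number zero on L_A, so

$$w(\beta)=\beta\cdot D_0-\sum_{j>n}k_j\,\beta\cdot D_j=\beta\cdot D_0-\sum_{i=1}^n\beta\cdot D_i. \tag{5.1}$$

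**Lemma 5.2.** *We have*

$$\mu(\beta)/2=\beta\cdot\Big(D_0+\sum_{j>n}D_j\Big),\qquad \omega(\beta)=\mu(\beta)/2+(A-1)\,w(\beta). \tag{5.2}$$

*In particular, L₁ is monotone. Every L_A is tamely monotone, using the standard complex structure.*

*Proof.* The form dz₁∧⋯∧dz_n/(f−f₀) has no zeros, and has simple poles along D₀ and the D_j with j > n. If γ parametrizes ∂Ω, the phase of this form on L_A is, up to a constant, that of γ′/(γ−f₀). This has winding number zero, which proves the first formula.

We check the second formula on generators of H₂(M,L_A).

- It holds on H₂(M).
- A section of Z over Ω has area A, Maslov index two and w = 1.
- Take a path in the closure of Z from L_A to the origin, avoiding D₀, and sweep it out by a circle subgroup of S. The resulting disc has zero area, zero Maslov index and w = 0.

The boundaries of these discs generate H₁(L_A), so (5.2) follows.

The divisor E = Σ_{j>n}(k_j+1)D_j is anticanonical, hence ample, and it misses L_A. Let σ be its defining section, and choose a Hermitian metric with positive curvature form Θ. Put ϱ = log|σ|², and normalize dd^c so that dd^cϱ = −Θ away from E.

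Choose a smooth convex function g that is constant near −∞ and equals the identity on a half-line containing ϱ(L_A) in its interior. Then

$$\alpha=\Theta+dd^cg(\varrho)=(1-g')\,\Theta+g''\,d\varrho\wedge d^c\varrho$$

is smooth and semipositive. It vanishes near L_A and represents intersection with E in H²(M,L_A;ℝ). Therefore η = (ω+(A−1)α)/A is Kähler and vanishes on L_A. By (5.1) and (5.2), its relative class is μ/2. ∎

**Lemma 5.3.** *The Maslov two discs through a generic point P ∈ L_A are as follows. All are regular and count with sign +1.*

- *There is one disc that meets D₀ once and misses all the toric divisors.*
- *For each j > n and each map ι: {1,…,k_j} → {1,…,n}, there is one disc that meets D_j once, meets D_i exactly |ι⁻¹(i)| times for 1 ≤ i ≤ n, and misses D₀ and the remaining toric divisors.*

*Proof.* By (5.2) and positivity of intersections, a Maslov two disc u meets exactly one of the divisors D₀ and D_j, j > n, and meets it once. Parametrize u so that this happens at 0 and u(1) = P. Put g = f∘u.

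If u meets D₀, then g has no poles and takes the value f₀ once. So g is a biholomorphism onto Ω.

Suppose that u meets D_j. Then g omits f₀, and hence, by degree, the whole interior of Ω. If k_j = 0, then g has no poles and is constant. If k_j > 0, its only pole is at 0 and has order k_j. It is then the k_j-fold cover of the complementary disc in CP¹ that is branched only over ∞. In particular, it has k_j simple zeros.

In all cases g is determined by g(1) = f(P). At each zero of g, exactly one z_i∘u vanishes, and this defines ι. The data g and ι determine the divisor of each z_i∘u and its modulus on the boundary. There is exactly one meromorphic function with these data and the value z_i(P) at 1, by Blaschke products and the Dirichlet problem.

Conversely, the product of these n functions is g. Indeed, its ratio with g has no zeros or poles, has modulus one on the boundary, and equals one at 1. So the functions define a disc in M with boundary on L_A and the stated intersections.

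For regularity and signs, consider the holomorphic subbundle of u*TM spanned generically by the vector fields of S. Its real boundary condition is tangent to the S-orbits.

- If g is nonconstant, these vector fields are independent everywhere along u, so the subbundle pair is trivial. The quotient has Maslov index two, and du identifies it with the tangent pair of the disc.
- If g is constant, then u(z) = z^{ν_j}·P. The subbundle pair is the sum of the tangent pair of the disc and a trivial pair, and the quotient is trivial.

Thus the linearized operator is triangular. Its diagonal terms and boundary framing are those of the standard disc on a product torus in ℂ×(ℂ^×)^{n−1}. Scaling the off-diagonal terms to zero preserves surjectivity of the operator and of evaluation at 1. So u is regular and has the sign of the standard disc, which is +1 [Cho].

Finally, no rational curve of Chern number one passes through a generic P, so there are no nodal contributions. ∎

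### 5.3. A critical character

Let x ∈ V⊗ℂ_p have unit coordinates, with s = s(x) ≠ 0. Define

$$\chi_x(\beta)=s^{\beta\cdot D_0}\prod_{i=1}^n(x_i/s)^{\beta\cdot D_i}\prod_{j>n}x_j^{\beta\cdot D_j}.$$

By (5.1), χ_x restricts to b_x on H₂(M), and

$$v_p(\chi_x(\beta))=v_p(s)\,w(\beta). \tag{5.3}$$

**Lemma 5.4.** *The character χ_x is critical.*

*Proof.* The winding numbers of f−f₀, z₁,…,z_n span H¹(L_A;K). So it suffices to pair (3.1) with each of them.

The first disc of Lemma 5.3 has weight s. The discs meeting D_j have total weight x_j(Σ_{i≤n} x_i/s)^{k_j} = x_j. Pairing with the winding number of f−f₀ therefore gives

$$s-\sum_{j>n}k_jx_j.$$

This vanishes, as one sees by summing the components of the relation Σ x_iν_i = 0.

The function z_i has winding number zero on the first disc, and ν_{j,i} + |ι⁻¹(i)| on the disc labelled (j,ι). Summing with weights gives

$$\sum_{j>n}x_j\Big(\nu_{j,i}+k_j\frac{x_i}{s}\Big)=-x_i+s\cdot\frac{x_i}{s}=0.\qquad∎$$

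Now choose the vertex, p and x by Lemma 5.1. By Lemmas 5.2 and 5.4 and equation (5.3), the pair (L₁,χ_x) satisfies all the hypotheses of Theorem 4.1. This proves Theorems A–C for toric M, apart from the statements specific to CPⁿ.

### 5.4. Projective space

For CPⁿ we have k = n. Take x = (1,…,1) and a prime p dividing n. Then b_x = 1 and s = n. For 1 < A < 1+1/n, scale the valuation so that

$$v(n)=A-1.$$

By (5.2) and (5.3), Proposition 3.1 applies to (L_A,χ_x). For the same valuation, it applies to the Clifford torus with the trivial character, which is critical [Cho].

Here QH⁰ = K[u]/(u^{n+1}−1), where u is the hyperplane class divided by q. Multiplying q by an (n+1)-st root of unity preserves the Floer complexes and their levels, and is compatible with PSS. These symmetries permute the field idempotents transitively. So all field idempotents give the same quasimorphism r_A and the same functional ζ_A.

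Hence (3.3) holds, for this one functional, on every Hamiltonian image of L_A and of the Clifford torus. As in Theorem 4.1(b), any two of these tori intersect. This completes Theorem C.

On CPⁿ the homomorphism I vanishes [EP]. So each −vol(M)·r_A descends to a Hofer-Lipschitz Calabi quasimorphism on Ham(CPⁿ).

Suppose that Σ a_i r_{A_i} = 0 for distinct A_i. The Calabi property gives Σ a_i = 0, and so Σ a_i ζ_{A_i} = 0. Choose the discs Ω strictly nested, so that the tori L_{A_i} are disjoint. Evaluating on a function equal to 1 on one torus and 0 on the others gives a_i = 0. This completes Theorem B for CPⁿ.

## 6. The remaining del Pezzo surfaces

The non-toric del Pezzo surfaces are the blow-ups X_k of CP² at k points, 4 ≤ k ≤ 8. For a monotone torus, write W(ρ) = Σ n_β ρ(∂β) for its disc potential. The character χ(β) = ρ(∂β) is critical exactly when ρ is a critical point of W. We use two results.

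**Pascaleff–Tonkonog** [PT, Theorem 1.2, §4 and Table 1]. The surface X_k contains a monotone torus with the potential listed below. For each edge of the Newton polygon, with primitive edge vector a, it also contains a mutated monotone torus. The potential of the mutated torus is obtained by the substitution

$$z^m\mapsto z^m(1+z^a)^{\pm\det(a,m)},\qquad z=(x,y).$$

**Smith** [Sm, Theorem A]. The closed–open map identifies the localization of the Jacobian ring of W at its isolated critical points with a direct factor of quantum cohomology. In particular, a nondegenerate critical point gives a field idempotent e with CO_χ(e) = 1.

Put ϑ = (1+√5)/2. Logarithmic differentiation verifies the following critical points.

| k | W | critical point ρ |
|---|---|---|
| 4 | (1+x+y)(1+1/x)(1+1/y) − 3 | (ϑ, ϑ) |
| 5 | (1+x)²(1+y)²/(xy) − 4 | (1, 1) |
| 6 | (1+x+y)³/(xy) − 6 | (1, 1) |
| 7 | (1+x+y)⁴/(xy) − 12 | (1/2, 1/2) |
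| 8 | (1+x+y)⁶/(xy²) − 60 | (1/3, 2/3) |

Each W has nonnegative coefficients and a two-dimensional Newton polygon. Its Hessian in logarithmic coordinates is therefore positive definite at positive real points. So all these critical points are nondegenerate.

Embed $\overline{\mathbb Q}$ in ℂ₂. For k = 7 and 8, a coordinate of ρ is not a 2-adic unit, and Theorem 4.1 applies with b = 1.

For k = 4 and 6, mutate along the edge with a = (1,−1). For k = 5, use a = (1,0). In each case 1+ρ^a = 2, so the substitution is a local biholomorphism at the point in question. The mutated potential thus has a nondegenerate critical point ρ′ with

$$(\rho')^m=\rho^m\,2^{\mp\det(a,m)}.$$

The coordinates of ρ are algebraic units, so some coordinate of ρ′ is not a 2-adic unit. Theorem 4.1 applies again.

This completes the proofs of Theorems A, B and C. ∎
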